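\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper,height=240mm,width=165mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand\R{{\mathbb R}}
\newcommand\BB{{\mathcal B}}
\newcommand\one{{\mathbf 1}}
\newcommand\eps{\varepsilon}
\newcommand\Wp{W_{\mathrm{pot}}}
\newcommand\Wo{W_{\mathrm{open}}}
\let\div=\relax\DeclareMathOperator{\div}{div}
\DeclareMathOperator{\curl}{curl}

\title{On the energy of force-free magnetic fields:\\
a counterexample to the Aly--Sturrock conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider force-free magnetic fields in a half-space or outside a ball,
whose lines are unknotted and attached to the boundary. The Aly--Sturrock
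conjecture asserts that such a field has at most the energy of the open
field with the same boundary flux. We prove that the conjecture is false in
both geometries, and that the ratio of the two energies can be arbitrarily
large. More precisely, the classical bound of the energy by a weighted $L^2$
norm of the flux fails when $L^2$ is replaced by $L^p$ with $1<p<2$. The proof
combines an integral identity for the stress of a localized field with a
weighted convolution estimate.
\end{abstract}

\section{Introduction}

In the solar corona, magnetic forces are much stronger than gas pressure and
gravity. An equilibrium is therefore described, to a first approximation, by a
magnetic field which exerts no force on its own current. Flares and coronal
mass ejections draw on the energy of such fields, and they are too fast to
modify the flux through the solar surface. This leads to the question of how
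much energy an equilibrium with a given flux can contain.

The equations of a force-free field are
\begin{equation}\tag{FF}
\curl B=\alpha B,\qquad \div B=0\qquad\text{in } D,
\end{equation}
where the scalar function $\alpha$ is one of the unknowns. The domain $D$ is
the half-space $\{x_3>0\}$ or the exterior $\{|x|>1\}$ of the unit ball
of~$\R^3$. We denote by $n$ its outer unit normal. The flux distribution and
the energy of $B$ are
$$q=B\cdot n\big|_{\partial D}\qquad\text{and}\qquad
W(B)=\frac12\int_D|B|^2\,dx.$$

An eruption stretches the field lines to infinity. The resulting \emph{open
field} \cite{BS} is obtained by taking the potential field with flux $|q|$ and
reversing those of its lines which are rooted in $\{q<0\}$. Let $\Wo(q)$ be its
energy. The Aly--Sturrock conjecture goes back to \cite{Aly84}. In the form
considered by Aly \cite{Aly91} and Sturrock \cite{Stu}, it states that
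\begin{equation}\label{AS}
W(B)\le \Wo(q)
\end{equation}
for every force-free field of finite energy whose lines are all unknotted and
connected to~$\partial D$.

The papers \cite{Aly91,Stu} give variational arguments in favor of \eqref{AS},
which presuppose that a field of maximal energy exists. The inequality has since
been treated as a basic constraint on models of eruptions (see, {\it e.g.},
\cite{ADK,For}). Numerical computations show that it can be exceeded by a
moderate amount when the field contains a flux rope detached from the boundary
\cite{FFTL,HLX}, but these fields do not satisfy the topological hypothesis. The
closest result to ours is due to Choe and Cheng \cite{CC}. They computed
equilibria made of two interwound flux systems, with current sheets, whose
energy is somewhat above $\Wo$. To our knowledge, neither a proof of \eqref{AS}
nor a rigorous counterexample has been given.

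We show here that \eqref{AS} fails for smooth fields, even if its right-hand
side is multiplied by an arbitrary constant.

\paragraph{Definitions and notations.}
\begin{enumerate}
\item For $1\le p<\infty$, the weighted space $L^p_1(\partial D)$ is normed by
$$\|f\|_{L^p_1}=\Bigl(\int_{\partial D}|f(x)|^p(1+|x|)^p\,dS\Bigr)^{1/p}.$$

\item The energy of the potential field with flux $f$ is
$$\Wp(f)=\sup_{\zeta\in C_c^\infty(\overline D)}
\Bigl(\int_{\partial D}f\zeta\,dS-\frac12\int_D|\nabla\zeta|^2\,dx\Bigr),$$
and $\Wo(q)=\Wp(|q|)$. The Sobolev trace inequality
$\|\zeta\|_{L^4(\partial D)}\le C\|\nabla\zeta\|_{L^2(D)}$ gives
\begin{equation}\label{trace}
\Wo(q)\le C\|q\|_{L^{4/3}(\partial D)}^2 .
\end{equation}

\item A simple arc in $D$ with its two ends on $\partial D$ is \emph{unknotted}
if, together with an arc of $\partial D$, it bounds a disc embedded
in~$\overline D$.

\item A solution of (FF) is \emph{anchored} if it has the following properties.
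\begin{itemize}
\item[--] $B$ and $\alpha$ belong to $C^\infty(\overline D)$, and
$B=O(|x|^{-3})$ at infinity.
\item[--] $B$ has no zero in $\overline D$.
\item[--] Every field line is an unknotted arc of finite length with both ends
on $\partial D$. For the exterior of the ball we allow two exceptions, which
are straight half-lines issued from~$\partial D$.
\end{itemize}
An anchored field has finite energy and zero net flux, and it satisfies the
hypotheses of the conjecture.
\end{enumerate}

\paragraph{Main results.}
Our first theorem disproves the conjecture.

\begin{theorem}\label{thm1}
Let $D$ be the half-space or the exterior of the unit ball. For every $A>0$
there exists an anchored force-free field $B$ in $D$, with compactly supported
current $\curl B$, such that
$$W(B)>A\,\Wo(q).$$
\end{theorem}

One may then ask which norms of the flux do control the energy. The next
theorem identifies the critical Lebesgue exponent. Its first part is the
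classical virial bound \cite{Aly84,Cha}, and only the second part is new.

\begin{theorem}\label{thm2}
Let $D$ be the half-space or the exterior of the unit ball.
\begin{enumerate}
\item Every solution $B\in C^\infty(\overline D)$ of \textup{(FF)} with
$B=O(|x|^{-3})$ satisfies $W(B)\le\|q\|_{L^2_1}^2$.
\item For every $p\in(1,2)$ and $A>0$ there exists an anchored force-free field
$B$, with compactly supported current, such that
$$W(B)>A\,\|B\|^2_{L^p_1(\partial D)}.$$
\end{enumerate}
\end{theorem}

The last norm involves all three components of $B$. By \eqref{trace},
Theorem~\ref{thm1} is a consequence of the case $p=4/3$.

\paragraph{Physical interpretation of Theorem~\ref{thm1}.}
Our fields depend on a small parameter~$h$. In this paragraph we disregard
powers of $\log(1/h)$.
\begin{enumerate}
\item A thin twisted ring of radius about $1+h$ carries a unit current. Its
tendency to expand is balanced by the attraction of a coaxial current loop of
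radius~$1$. The solar surface covers this loop and almost all of the ring. Only
a flat arch emerges, whose height is of order $h$ and whose length is of
order~$\sqrt h$.
\item The attraction is of order $1/h$. In equilibrium, the energy of the ring
per unit length must have the same size, so the arch stores an energy of order
$h^{-1/2}$. This energy lies extremely close to the center line of the ring.
There the field behaves like the inverse of the distance, a singularity that the
$L^p$ norms of the boundary values do not detect when $p<2$.
\item The core of the ring is exponentially thin and its lines are strongly
twisted. We make no claim of stability. Versions of \eqref{AS} restricted to
stable equilibria, or to sheared arcades, are not addressed in this paper.
\end{enumerate}

\paragraph{Main methods and organization of the paper.}
We take one idea from the work of Brandolese and Vigneron \cite{BV} on
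localization in magnetohydrodynamics, namely that localization imposes
identities on the integral of the stress tensor. In \cite{BV}, following
\cite{DS,BM}, the matrix $\int(u^ju^k-B^jB^k)$ is shown to be scalar for well
localized solutions. The static form of this principle is the virial theorem. It
is normally used as an obstruction, or to bound the energy from above. We apply
it to the field of the ring alone, and it then bounds the energy from
\emph{below}. We also estimate each component of the field
separately, by a convolution inequality in a weighted space that keeps track of
the small scale; estimates of a similar kind appear in \cite{BV}.

The picture of a partly buried torus is that of Titov and D\'emoulin \cite{TD},
whose configuration is an approximate equilibrium based on Shafranov's balance
of forces \cite{Sha}. We need exact solutions. We obtain them by the variational
method developed for vortex rings by Friedman and Turkington \cite{FT,Tur}; see
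also \cite{Abe} for force-free rings in a uniform field. We add two terms to the
usual functional. One adjusts the current of the buried loop. The other creates
a weak azimuthal field, which drives the lines that encircle the ring into the
boundary.

Section~\ref{sec-id} contains the stress identity and the axisymmetric form of
the equations. The convolution estimate is proved in Section~\ref{sec-conv} and
the rings are constructed in Section~\ref{sec-ring}. In Section~\ref{sec-end}
we prove the second part of Theorem~\ref{thm2}, and hence Theorem~\ref{thm1}.
Section~\ref{sec-L2} recalls the proof of the first part.

\section{The integral identities and the axisymmetric equations}
\label{sec-id}

The Maxwell stress of a vector field $b$ is
$T=b\otimes b-\frac12|b|^2\,\mathrm{Id}$.

\begin{lemma}\label{lem-stress}
Let $O=\R^3$ or $O=D$. Let $b\in C^\infty(\overline O)$ be divergence-free,
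with $|b|\le C(1+|x|)^{-3}$, and assume that $\curl b\times b$ has compact
support. Then
\begin{equation}\label{stress}
\frac12\int_O|b|^2\,dx=\int_O x\cdot(\curl b\times b)\,dx
-\int_{\partial O}x\cdot Tn\,dS .
\end{equation}
\end{lemma}

\begin{proof}
We have $\div T=\curl b\times b$. Multiply the $j$th component by $x_k$ and
integrate over $O\cap\{|x|<R\}$. The contribution of $\{|x|=R\}$ tends to zero
as $R\to\infty$, so that
$$\int_O T_{jk}\,dx=-\int_O x_k(\curl b\times b)_j\,dx
+\int_{\partial O}x_k(Tn)_j\,dS .$$
Since $\operatorname{tr}T=-\frac12|b|^2$, the trace of this identity is
\eqref{stress}.
\end{proof}

Let $(r,\phi,z)$ be the cylindrical coordinates of $x\in\R^3$, and let
$\bar x=(r,z)$. Points of the meridian half-plane $\Pi=\{r>0\}$ are written
$y=(r,z)$, with $dy=dr\,dz$. To two functions $\psi,F$ on $\Pi$ we associate
the divergence-free field
$$\BB[\psi,F]=\nabla\psi\times\nabla\phi+F\,\nabla\phi,\qquad
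|\BB[\psi,F]|^2=\frac{|\nabla\psi|^2+F^2}{r^2}.$$
The function $\psi$ is constant along its lines. With
$\Delta^*=\partial_r^2-r^{-1}\partial_r+\partial_z^2$, one has
$\curl\BB[\psi,F]=\BB[F,-\Delta^*\psi]$. This has two consequences. First, the
field is force-free, with $\alpha=f'(\psi)$, wherever
\begin{equation}\label{GS}
F=f(\psi)\qquad\text{and}\qquad-\Delta^*\psi=f(\psi)f'(\psi)
\end{equation}
for a smooth function $f$. Second, for any $b=\BB[\psi,F]$ and $y=\bar x$,
\begin{equation}\label{force}
x\cdot(\curl b\times b)
=-\frac1{r^2}\,y\cdot\bigl(\Delta^*\psi\,\nabla\psi+F\,\nabla F\bigr).
\end{equation}

A unit current on the circle $\{\bar x=y'\}$ generates the field
$K_{y'}=\BB[G(\cdot,y'),0]$, where
$$G(y,y')=\frac{rr'}{4\pi}\int_0^{2\pi}
\frac{\cos\theta\,d\theta}{\sqrt{r^2+r'^2-2rr'\cos\theta+(z-z')^2}}\,.$$
The field $K_{y'}$ is smooth away from that circle, including on the axis. The
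kernel $G$ is positive and symmetric, and
$G\omega=\int G(\cdot,y')\omega(y')\,dy'$ solves $-\Delta^*G\omega=r\omega$.

Set $a=(1,0)\in\Pi$, and let $V$ and $V'$ be the closed discs with center $a$
and radii $1/10$ and $1/20$. We shall use the following classical properties of
circular loops (see, {\it e.g.}, \cite[\S\S161--163]{Lamb}). Let $y'\in V$ and
$d=|y-y'|$. For $y\in V$,
\begin{subequations}
\begin{align}
\label{G1}
G(y,y')&=\frac{\sqrt{rr'}}{2\pi}
 \Bigl(\log\frac{8\sqrt{rr'}}{d}-2\Bigr)+O(d),\\
\label{G2}
\nabla_yG(y,y')&=-\frac{r'}{2\pi}\,\frac{y-y'}{d^2}+O\bigl(\log(1/d)\bigr).
\end{align}
For all $x\in\R^3$, with $y=\bar x$,
\begin{equation}\label{G3}
G(y,y')\le C\log\Bigl(1+\frac1d\Bigr),\qquad
\frac{c}{d(1+d)^2}\le|K_{y'}(x)|\le\frac{C}{d(1+d)^2}\,.
\end{equation}
\end{subequations}
The lower bound holds because $K_{y'}$ behaves like the field of a straight wire
near the loop, like a dipole at infinity, and has no zero. Indeed, its radial
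component has the sign of $z-z'$ off the axis, and its vertical component does
not vanish on the axis or in the plane of the loop. Finally, $K_a=\nabla\Omega$
outside the flat disc $\{r\le1,\ z=0\}$, where $\Omega$ is a constant multiple
of the solid angle subtended by this disc.

\section{Weighted convolution estimates on the boundary}
\label{sec-conv}

From now on $h>0$ is small. The constants $c,C>0$, and those implied in
$O(\cdot)$, do not depend on~$h$. The symbol $o(\cdot)$ refers to the limit
$h\to0$.

We keep the axis of symmetry fixed and move the domain. Let
\begin{equation}\label{Dh}
D_h=\{x_1>1+h/2\}\qquad\text{or}\qquad
D_h=\{|x+ke_1|>2\},\quad k=1-h/2 .
\end{equation}
In both cases $\R^3\setminus\overline{D_h}$ is an open convex set containing the
disc $\{r\le1,\ z=0\}$. Let $\tau(y)$ be the signed distance from the point with
Cartesian coordinates $(r,0,z)$ to $\partial D_h$, that is,
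$$\tau=r-1-h/2\qquad\text{or}\qquad \tau=\sqrt{(r+k)^2+z^2}-2 .$$
This function is $1$-Lipschitz. Let $U\subset\Pi$ be the closed disc with center
$a_h=(1+h,0)$ and radius~$h/4$. Then
\begin{equation}\label{tau}
\tau(a)=-h/2\qquad\text{and}\qquad \tau\ge h/4\quad\text{on } U .
\end{equation}

A direct computation shows that, for $\bar x\in V$,
\begin{equation}\label{angle}
x\in D_h\iff 1-\cos\phi<w(\bar x)\,\tau(\bar x),
\end{equation}
with equality on $\partial D_h$. Here $w=1/r$ in the first case and
$w=(\tau+4)/(2kr)$ in the second. On $V$ we have $1/2\le w\le3$ and $w\tau<1/2$.
In particular,
\begin{equation}\label{wedge}
x\in\overline{D_h}\ \text{ and }\ \bar x\in V\quad\Longrightarrow\quad
|\phi|<\pi/3\ \text{ and }\ |\bar x-a|\ge h/2 .
\end{equation}

The following estimate depends on the position of a current, but not on its
thickness.

\begin{proposition}\label{prop-conv}
Let $3/2<p<2$.
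\begin{enumerate}
\item For every measurable $f\ge0$ on $V$,
\begin{equation}\label{area}
\int_{\partial D_h\cap\{\bar x\in V\}}f(\bar x)\,dS
\le C\int_{V\cap\{\tau>0\}}f(y)\,\tau(y)^{-1/2}\,dy .
\end{equation}
\item For every finite positive measure $\nu$ on $V'$,
\begin{equation}\label{conv}
\Bigl\|\int K_{y'}\,d\nu(y')\Bigr\|_{L^p_1(\partial D_h)}
\le C_p\int|\tau(y')|^{\frac3{2p}-1}\,d\nu(y') .
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{angle}, the part of $\partial D_h$ under consideration consists, up to
a null set, of two sheets over $V\cap\{\tau>0\}$. On each of them
$dS=dy/|n\cdot e_\phi|$, and $|n\cdot e_\phi|$ equals $|\sin\phi|$ or
$\frac k2|\sin\phi|$. As $|\phi|<\pi/3$, we have
$\sin^2\phi\ge1-\cos\phi\ge\tau/2$. This proves \eqref{area}.

By Minkowski's inequality, it is enough to prove \eqref{conv} for a Dirac mass
at a point $y'\in V'$ with $\tau'=\tau(y')\ne0$. If $\bar x\notin V$, then
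$|K_{y'}(x)|\le C(1+|x|)^{-3}$. This region contributes a bounded amount to the
norm, which is acceptable because $|\tau'|\le1$ and $\frac3{2p}-1<0$.

If $\bar x\in V$, the weight $1+|x|$ is bounded, and \eqref{G3} gives
$$|K_{y'}(x)|\le C\bigl(|\tau-\tau'|+|z-z'|\bigr)^{-1}.$$
Since $\partial_r\tau\ge1/2$ on $V$, we may use $(\tau,z)$ as coordinates. Then
\eqref{area} yields
\begin{align*}
\int_{\partial D_h\cap\{\bar x\in V\}}|K_{y'}|^p\,dS
&\le C\int_0^\infty\!\!\int_\R
 \bigl(|\tau-\tau'|+|z|\bigr)^{-p}\,dz\,\frac{d\tau}{\sqrt\tau}\\
&=C\int_0^\infty|\tau-\tau'|^{1-p}\,\frac{d\tau}{\sqrt\tau}
\ \le\ C_p\,|\tau'|^{\frac32-p}.
\end{align*}
The last integral converges near $\tau'$ because $p<2$, and at infinity because
$p>3/2$. Its dependence on $|\tau'|$ follows by scaling.
\end{proof}

\section{Construction of thin force-free rings}
\label{sec-ring}

We fix the notations
\begin{equation}\label{param}
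m=\log(1/h),\qquad \Lambda=m/h,\qquad \eps=e^{-\Lambda},\qquad g=G(\cdot,a).
\end{equation}
Observe that $\eps$ tends to zero faster than any power of $h$.

\begin{proposition}\label{prop-ring}
For all small $h$, there exist a number $J=(\frac12+o(1))\,m$ and nonnegative
functions $\omega_0,\omega_1,F_0,F_1$ on $\Pi\setminus\{a\}$ such that, with
$$\psi=Jg+G\omega_0+G\omega_1\qquad\text{and}\qquad F=(F_0^2+F_1^2)^{1/2},$$
the following properties hold.
\begin{enumerate}
\item Outside the circle $\{\bar x=a\}$, the field $B=\BB[\psi,F]$ is smooth and
force-free, with a smooth factor $\alpha$, and $F$ is constant along its lines.
\item The functions $\omega_0$ and $F_0$ are smooth. They are supported in a
disc of radius $2\eps^{1/4}$ whose center is $a_h+o(h)$, and
\begin{equation}\label{core}
\int\omega_0\,dy=1,\qquad r\omega_0\nabla\psi=F_0\nabla F_0,\qquad
\int F_0^2\,dy\le C\Lambda .
\end{equation}
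\item The functions $\omega_1$ and $F_1$ vanish outside $V'$. Moreover,
$\omega_1\le2h$, $F_1>0$ on $U$, and $F_1(y)\le C\sqrt m$ for $|y-a|\ge h/2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a smooth convex function $H$ on $\R$ such that $H(t)=0$ for $t\le0$,
$H(t)=e^{-1/t}$ for small $t>0$, and $H'(t)=1$ for $t\ge1$. Then $\sqrt H$ is
smooth. For $s\in[0,1]$, let $H^*(s)=\sup_t\,(st-H(t))$. The supremum is
attained for some $t\in[0,1]$, so $H^*$ is convex and Lipschitz, and
$0\le H^*(s)\le s$. Also,
\begin{equation}\label{young}
st-H^*(s)\le H(t),\qquad\text{with equality if and only if } s=H'(t).
\end{equation}

\medskip\noindent\textbf{The variational problem.}
Let $\mathcal A$ be the set of pairs $(\omega_0,\omega_1)$, with $\omega_0$
supported in $U$ and $\omega_1$ supported in $V$, such that
$$0\le r\omega_0\le\eps^{-2},\qquad \int\omega_0\,dy=1,\qquad
0\le r\omega_1\le h .$$
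This is a nonempty, convex and weakly compact subset of $L^2(V)^2$. Put
$\omega=\omega_0+\omega_1$ and $g_h=\frac1{2\pi}(\log(8/h)-2)$. We maximize
$E=Q-P$ over $\mathcal A$, where
\begin{align*}
Q&=\frac12\int\omega\,G\omega\,dy
 -\frac m{8\pi}\exp\Bigl(4\pi g_h-4\pi\int g\,\omega\,dy\Bigr),\\
P&=\eps^{-2}\int_U H^*(\eps^2r\omega_0)\,\frac{dy}r
 +h\int_V H^*\Bigl(\frac{r\omega_1}h\Bigr)\frac{dy}r
 +m^{3/2}\int_V\omega_1\,dy .
\end{align*}
Since $G\in L^2(V\times V)$ and $g\in L^2(V)$, the functional $Q$ is weakly
continuous on $\mathcal A$. The functional $P$ is convex and continuous. Hence a
maximizer $(\omega_0,\omega_1)$ exists. The gradient of $Q$ at this point is
\begin{equation}\label{defJ}
\psi=G\omega+Jg,\qquad\text{with}\quad
J=\frac m2\exp\Bigl(4\pi g_h-4\pi\int g\,\omega\,dy\Bigr).
\end{equation}

Let $(\tilde\omega_0,\tilde\omega_1)\in\mathcal A$. We move from the maximizer
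towards this pair along a segment, differentiate $Q$, and use the convexity of
$P$. This gives
\begin{equation}\label{linear}
\int\psi\,(\tilde\omega_0+\tilde\omega_1)\,dy-P(\tilde\omega_0,\tilde\omega_1)
\le\int\psi\,\omega\,dy-P(\omega_0,\omega_1).
\end{equation}
By the intermediate value theorem, there is $\mu\in\R$ such that
$\eps^{-2}\int_UH'(\psi-\mu)\,r^{-1}dy=1$. By \eqref{young} and the mass
constraint, the left-hand side of \eqref{linear} is at most
$$\mu+\eps^{-2}\int_UH(\psi-\mu)\,\frac{dy}r
+h\int_VH(\psi-m^{3/2})\,\frac{dy}r\,,$$
and this value is attained by exactly one element of $\mathcal A$. That element
must be our maximizer, so that
\begin{equation}\label{EL}
r\omega_0=\eps^{-2}H'(\psi-\mu)\,\one_U,\qquad
r\omega_1=h\,H'(\psi-m^{3/2})\,\one_V .
\end{equation}
We have to show that these functions vanish near $\partial U$ and $\partial V$
respectively.

\medskip\noindent\textbf{The position of the ring.}
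Consider for the moment an arbitrary pair in $\mathcal A$. For $y\in U$, set
$$Y=\frac{y-a}h,\qquad
\ell(y)=\frac1\Lambda\int\log\frac1{|y-y'|}\;\omega_0(y')\,dy'\ \ge0 .$$
Thus $r=1+hY_1$ and $3/4\le|Y|\le5/4$. We have $\omega_0\le\eps^{-2}$ and
$\log(1/d)\le\Lambda+\log^+(\eps/d)$. Therefore, for every measurable
$Z\subset U$,
\begin{equation}\label{bath}
\int_Z\log\frac1{|y-y'|}\;\omega_0(y')\,dy'\le\Lambda\int_Z\omega_0\,dy'+C .
\end{equation}
In particular, $\ell\le1+C/\Lambda$. By \eqref{G1}, we have on $U$
\begin{equation}\label{onU}
G\omega_0=\frac{\Lambda}{2\pi}\,r\ell+O(1),\qquad
g=g_h-\frac1{2\pi}\log|Y|+O(hm).
\end{equation}
By \eqref{G3}, $G\omega_1=O(h)$ on $\Pi$ and $\int g\,\omega_1\,dy=O(h)$.
Finally, $0\le P\le C$. Since $hm^2\to0$, we obtain, uniformly on~$\mathcal A$,
\begin{equation}\label{E}
E=\frac\Lambda{4\pi}\int r\,\ell\,\omega_0\,dy
-\frac m{8\pi}\exp\Bigl(2\int\log|Y|\;\omega_0\,dy\Bigr)+O(1).
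\end{equation}

Take $\omega_1=0$, and let $\omega_0$ be uniformly distributed on the disc with
center $a_h$ and radius~$\eps$. This pair belongs to $\mathcal A$, and
$\ell\ge1-(\log2)/\Lambda$ on the disc. As $\Lambda h=m$, it follows that
\begin{equation}\label{Elow}
\max_{\mathcal A}E\ge\frac\Lambda{4\pi}+\frac m{8\pi}-C .
\end{equation}

We now return to the maximizer. Let $y^*=a+hY^*$ be a maximum point of $\ell$
on $U$. Since $r\le1+2h$ on $U$, \eqref{E} and \eqref{Elow} give
$\ell(y^*)\ge1-Ch$. Let $S$ be the disc with center $y^*$ and radius
$\sqrt\eps$, and let $\sigma$ be the mass of $\omega_0$ outside~$S$. By
\eqref{bath},
$$\ell(y^*)\le(1-\sigma)+\sigma/2+C/\Lambda .$$
Hence $\sigma\le Ch$, and consequently
$$\int r\,\omega_0\,dy=1+hY_1^*+O(h^2),\qquad
\exp\Bigl(2\int\log|Y|\;\omega_0\,dy\Bigr)=|Y^*|^2+O(h).$$
We insert this in \eqref{E} and use $\ell\le1+C/\Lambda$. We find
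$$E\le\frac\Lambda{4\pi}+\frac m{8\pi}\bigl(2Y^*_1-|Y^*|^2\bigr)+C
=\frac\Lambda{4\pi}+\frac m{8\pi}\bigl(1-|Y^*-(1,0)|^2\bigr)+C .$$
Comparison with \eqref{Elow} shows that $|Y^*-(1,0)|^2\le C/m$. Thus
$y^*=a_h+o(h)$ and $S\subset U$. Moreover, \eqref{defJ} and \eqref{onU} give
$J=(\frac12+o(1))\,m$.

\medskip\noindent\textbf{The supports of the currents.}
On $U$ we have $Jg=O(m^2)=o(\Lambda)$. Therefore
\begin{equation}\label{psiU}
\psi=\frac\Lambda{2\pi}\bigl(\ell+o(1)\bigr)\qquad\text{uniformly on } U .
\end{equation}
On $S$,
$$\ell\ge\frac{1-\sigma}\Lambda\log\frac1{2\sqrt\eps}=\frac12-o(1).$$
By \eqref{EL}, $r\omega_0=\eps^{-2}$ on $U\cap\{\psi\ge\mu+1\}$. The area of
this set is thus at most $2\eps^2$, and it cannot contain $S$. It follows that
$$\mu\ge\frac\Lambda{2\pi}\Bigl(\frac12-o(1)\Bigr).$$
On the other hand, a point $y\in U$ with $|y-y^*|\ge2\eps^{1/4}$ is at a distance
at least $\eps^{1/4}$ from~$S$. By \eqref{bath} it satisfies
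$\ell(y)\le\frac14+\sigma+C/\Lambda$, and \eqref{psiU} gives
\begin{subequations}\label{supports}
\begin{equation}
\psi(y)<\mu\qquad\text{if } y\in U \text{ and } |y-y^*|\ge2\eps^{1/4}.
\end{equation}
Outside $V'$, \eqref{G3} gives $\psi\le Cm$. On $U$ we have
$\psi\ge Jg\ge cm^2$. Hence
\begin{equation}
\psi<m^{3/2}\quad\text{outside } V',\qquad \psi>m^{3/2}\quad\text{on } U .
\end{equation}
\end{subequations}

\medskip\noindent\textbf{The azimuthal field.}
Define
$$F_0=\eps^{-1}\sqrt{2H(\psi-\mu)}\;\one_U,\qquad
F_1=\sqrt{2h\,H(\psi-m^{3/2})}\,.$$
By \eqref{EL} and \eqref{supports}, every point of $\Pi\setminus\{a\}$ has a
neighborhood in which \eqref{GS} holds, with a function $f$ that is smooth on
the range of $\psi$. As $\omega$ is bounded, elliptic regularity shows that
$\psi$ is smooth in $\Pi\setminus\{a\}$. Near the axis, $F=0$ and
$B=JK_a+\int K_{y'}\,\omega(y')\,dy'$ is smooth and curl-free. This proves the
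first assertion.

The statements on the supports and on the positivity of $F_1$ follow from
\eqref{supports}. The identity $r\omega_0\nabla\psi=F_0\nabla F_0$ follows from
\eqref{EL}. Next, $H(t)\le tH'(t)$ by convexity, and $\psi-\mu\le\Lambda$ on $U$
by \eqref{psiU}. Thus $F_0^2\le2\Lambda r\omega_0$, which completes
\eqref{core}.

Finally, \eqref{G3} and the bound $\omega_0\le\eps^{-2}$ give
$G\omega_0\le C\Lambda$ on $\Pi$, as in \eqref{bath}. For $|y-a|\ge h/2$ we also
have $Jg\le Cm^2$. At such points, $F_1^2\le2h\psi\le Cm$.
\end{proof}

\section{Proof of Theorem~\ref{thm1} and of the second part of
Theorem~\ref{thm2}}
\label{sec-end}

Let $B$ be the field given by Proposition~\ref{prop-ring}. Its singular circle
does not meet $\overline{D_h}$. Hence $B$ is a smooth solution of (FF) in
$\overline{D_h}$, and its current vanishes unless $\bar x\in V'$. By \eqref{G3},
\begin{equation}\label{decay}
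|B(x)|\le Cm\,(1+|x|)^{-3}\qquad\text{if } \bar x\notin V .
\end{equation}

\subsection{The lower bound for the energy}

Let $v=G\omega_0$, and let $b=\BB[v,F_0]$ be the field of the ring alone. It is
smooth in $\R^3$, it is $O(|x|^{-3})$, and its current has compact support. We
apply Lemma~\ref{lem-stress} with $O=\R^3$. By \eqref{force} and \eqref{core},
$$x\cdot(\curl b\times b)
=\frac1{r^2}\,y\cdot\bigl(r\omega_0\nabla v-F_0\nabla F_0\bigr)
=-\frac{\omega_0}r\;y\cdot\nabla(\psi-v).$$
The internal structure of the ring has disappeared from the right-hand side, and
we get
$$\frac12\int_{\R^3}|b|^2\,dx
=-2\pi\int\omega_0\;y\cdot\nabla\bigl(Jg+G\omega_1\bigr)\,dy .$$
On the support of $\omega_0$ we have $y=a_h+o(h)$. There, \eqref{G2} gives
$y\cdot\nabla g=-(1+o(1))/(2\pi h)$ and $\nabla G\omega_1=O(h)$. Therefore
\begin{equation}\label{energyb}
\int_{\R^3}|b|^2\,dx=(1+o(1))\,\frac{2J}h=(1+o(1))\,\frac mh\,.
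\end{equation}

Almost all of this energy lies in the solid torus $\{\bar x\in U\}$. Indeed,
outside this torus, \eqref{G3} gives $|b|\le Cd^{-1}(1+d)^{-2}$ with
$d=|\bar x-a_h|\ge h/4$. Hence
$$\int_{\{\bar x\notin U\}}|b|^2\,dx\le Cm .$$
Inside the torus, since $F\ge F_0$,
$$|B|\ge|\BB[\psi,F_0]|\ge|b|-|\BB[\psi-v,0]|\ge|b|-Cm/h .$$
The torus has volume $O(h^2)$, so the square of the last term has integral
$O(m^2)$. As $m^2=o(m/h)$, we deduce from \eqref{energyb} that
$$\int_{\{\bar x\in U\}}|B|^2\,dx\ge\frac m{2h}\,.$$
By \eqref{tau} and \eqref{angle}, a fraction at least $c\sqrt h$ of each circle
$\{\bar x=y\}$, $y\in U$, lies in~$D_h$. Since $|B|$ does not depend on $\phi$,
we conclude that
\begin{equation}\label{lower}
\frac12\int_{D_h}|B|^2\,dx\ge c\,m\,h^{-1/2}.
\end{equation}

\subsection{The upper bound for the boundary values}

Let $3/2<p<2$. We write
$$B=JK_a+\int K_{y'}\,\omega_0(y')\,dy'+\int K_{y'}\,\omega_1(y')\,dy'
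+F\,\nabla\phi .$$
By \eqref{conv} and \eqref{tau}, the $L^p_1(\partial D_h)$ norms of the first
two terms are at most $CJh^{\frac3{2p}-1}$ and $Ch^{\frac3{2p}-1}$. The norm of
the third one is at most $Ch\int_{V'}|\tau|^{\frac3{2p}-1}dy\le Ch$.

For the last term we use $F\le F_0+F_1$. By \eqref{wedge} and
Proposition~\ref{prop-ring}, the contribution of $F_1$ is at most $C\sqrt m$.
The support of $F_0$ is contained in $U$ and has area $O(\eps^{1/2})$. So
\eqref{area}, \eqref{core} and H\"older's inequality give
$$\int_{\partial D_h}F_0^p\,dS\le Ch^{-1/2}\int F_0^p\,dy
\le Ch^{-1/2}\Lambda^{p/2}\,\eps^{(2-p)/4}=o(1).$$
Altogether, $\|B\|_{L^p_1(\partial D_h)}\le C_p\,m\,h^{\frac3{2p}-1}$. Using
H\"older's inequality where $\bar x\in V$, and \eqref{decay} elsewhere, we obtain
more generally
\begin{equation}\label{upper}
\|B\|_{L^s_1(\partial D_h)}\le C_{p,s}\,m\,h^{\frac3{2p}-1}
\qquad(1<s\le p).
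\end{equation}

\subsection{The field lines}

We check that $B$ is anchored in $D_h$. The field is smooth and bounded on
$\overline{D_h}$, so a solution of $\dot x=B(x)$ can be continued as long as it
stays in this set. The functions $\psi$ and $F$ are constant along it. We
distinguish two cases.

\paragraph{Lines on which $F>0$.}
Here $B\ne0$ and $\bar x\in V'$. The angle $\phi$ increases at the rate
$F/r^2$, which is bounded below along the line. By \eqref{wedge}, the trajectory
leaves $\overline{D_h}$ in finite time, both forwards and backwards. A field
line of $D_h$ is therefore a compact arc with both ends on $\partial D_h$, and
it meets each meridian half-plane at most once.

The origin is an interior point of the convex set $\R^3\setminus D_h$. For each
point $x$ of the arc, the intersection of $[0,x]$ with $\overline{D_h}$ is thus
a segment joining $x$ to a point of $\partial D_h$ which depends continuously
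on~$x$. These segments lie in distinct meridian half-planes, and they reduce to
a point only at the two ends of the arc. Their union is an embedded disc, so the
line is unknotted.

\paragraph{Lines on which $F=0$.}
Here $\bar x\notin U$, since $F_1>0$ on $U$. Hence
$|\bar x-y'|\ge c\,|\bar x-a|$ for all $y'$ in the support of $\omega_0$. Also,
the field generated by $\omega_1$ is bounded by $Ch(1+|x|)^{-3}$. From
\eqref{G3} we deduce that $|B-JK_a|\le C|K_a|$. Since $J\to\infty$, for small
$h$ we have
\begin{equation}\label{lyap}
B\cdot\nabla\Omega=B\cdot K_a\ge|K_a|^2>0 .
\end{equation}
In particular, $B\ne0$. Recall that $\Omega$ is smooth on $\overline{D_h}$.

Assume that the line is not contained in the axis. Then $\psi$ is a positive
constant along it. Since $\psi\to0$ at infinity, the trajectory is bounded. On
bounded subsets of $\overline{D_h}$, the function $\Omega$ is bounded and $|K_a|$
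is bounded below. By \eqref{lyap}, the trajectory leaves $\overline{D_h}$ in
finite time in both directions. The field line is again a simple compact arc
with both ends on $\partial D_h$.

This arc lies in one meridian half-plane. The section of $\overline{D_h}$ by
that half-plane is simply connected, and the section of $\partial D_h$ is a
straight line or an arc of a circle. The field line and the part of this curve
between its ends form a Jordan curve, which bounds a planar disc
in~$\overline{D_h}$. So the line is unknotted.

It remains to consider the axis. It does not meet the half-space $D_h$. Its
intersection with the exterior of the ball consists of two straight half-lines
issued from the sphere, which are the two permitted exceptions.

\subsection{Conclusion}

Let $1<s<2$, and choose $p$ with $\max\{s,3/2\}<p<2$. By \eqref{lower} and
\eqref{upper},
$$\frac{\frac12\int_{D_h}|B|^2\,dx}{\|B\|^2_{L^s_1(\partial D_h)}}
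\ge c\,\frac{h^{\frac32-\frac3p}}{\log(1/h)}\longrightarrow+\infty
\qquad\text{as } h\to0 .$$
The domain $D_h$ is mapped onto $D$ by a rotation, a bounded translation and a
dilation of ratio $1$ or $1/2$. These transformations preserve the class of
anchored force-free fields, and they change the above quotient by a factor
bounded above and below. This proves the second part of Theorem~\ref{thm2}.
Taking $s=4/3$ and using \eqref{trace}, we obtain Theorem~\ref{thm1}.\qed

\section{The energy bound for square integrable fluxes}
\label{sec-L2}

We finally recall why the first part of Theorem~\ref{thm2} holds
\cite{Aly84,Cha}. Let $B_t$ denote the tangential part of $B$ on $\partial D$.
Since $\curl B\times B=0$, Lemma~\ref{lem-stress} reads
$W(B)=-\int_{\partial D}x\cdot Tn\,dS$.

For the exterior of the unit ball, $n=-x$, and
$$W(B)=\frac12\int_{\partial D}\bigl(q^2-|B_t|^2\bigr)\,dS
\le\frac12\|q\|_{L^2}^2 .$$
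For the half-space, $x\cdot n=0$, and
$W(B)=-\int_{\partial D}q\;x\cdot B_t\,dS$. Integrating the third component of
$\div T=0$ over $D$ gives $\|B_t\|_{L^2}=\|q\|_{L^2}$. Hence
$$W(B)\le\bigl\||x|\,q\bigr\|_{L^2}\,\|q\|_{L^2}\le\|q\|_{L^2_1}^2 .$$
This completes the proof of Theorem~\ref{thm2}.\qed

\end{document}
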